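\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sS}{\mathsf S}
\newcommand{\sK}{\mathsf K}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\mathrm d}
\newcommand{\jx}{\langle x\rangle}

\title{The Rydberg--Ritz formula for many-electron atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}

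\begin{document}

\begin{abstract}
We study the bound states of a non-relativistic neutral atom or positive ion near its ionization threshold. The number of electrons is arbitrary, the Pauli principle is imposed, and the nuclear mass may be finite or infinite.

We consider any symmetry sector whose threshold lies below that of double ionization. We prove that all but finitely many of its eigenvalues form finitely many Rydberg series, one for each channel. The quantum defect of each series has a complete asymptotic expansion in even inverse powers of the effective quantum number. This derives the formula of Rydberg and Ritz from the many-body Schr\"odinger equation. The limits of the quantum defects are the eigenphases of a scattering matrix at the threshold. The proof combines a Born--Oppenheimer lower bound, which counts the eigenvalues up to a constant, with quasimodes that are accurate to all orders.
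\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Motivations}
Rydberg \cite{Ry90} observed that the energy levels of an atom fall into hydrogen-like series, in which the quantum number is shifted by an almost constant \emph{quantum defect}. Ritz \cite{Ri03} added a correction to this shift. In present-day form their law reads
\begin{equation}\label{eq:RR}
 E_n=\Sigma-\frac{\mathrm{Ry}}{(n-\delta_n)^2},\qquad
 \delta_n=\mu_0+\frac{\mu_1}{(n-\delta_n)^2}+\frac{\mu_2}{(n-\delta_n)^4}+\cdots
\end{equation}
It asserts that $\delta_n$ has a limit, and that neither odd powers nor logarithms occur in the corrections. It is a standard tool for extracting ionization energies $\Sigma$ from measured spectra.

Hartree \cite{Ha28} derived \eqref{eq:RR} for one electron in a local central potential that is Coulombic at large distances. Quantum defect theory \cite{Ham55,Se83} extends this picture to several channels and links the defects to scattering phases. A real atom is not of this form: the outer electron is exchanged with the inner ones, it polarizes them at every distance, and the nucleus recoils. For this reason the validity of \eqref{eq:RR} for helium has been examined numerically, see Drake \cite{Dr94}.

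On the mathematical side, the existence of infinitely many bound states goes back to Zhislin \cite{Zh60}; see also \cite{ZS65,Si70}. Vugalter and Zhislin \cite{VZ92} obtained asymptotics of their counting function in symmetry sectors. Such asymptotics do not detect a quantum defect, which changes the count by a bounded amount. The low-energy resolvent of one-body attractive Coulomb-like operators is analyzed in \cite{FS04,Su22}. Skibsted and Wang \cite{SW24} treat eigenfunctions, resolvents and scattering at two-cluster thresholds of $N$-body systems. We know of no proof, even for helium, that $\delta_n$ converges. In this paper we prove \eqref{eq:RR} to all orders, for any number of electrons.

Our starting point is the way Dauge, Lafranche and Ourmi\`eres-Bonafos \cite{DLO18} show that the Fichera layer has finitely many bound states. They discard a bounded region and project each remaining cross-section on its ground state. The transverse gap absorbs the rest, and they are left with a one-dimensional operator. Here the cross-section is the residual ion and the one-dimensional operator is that of hydrogen. What comes out finite is the number of eigenvalues \emph{in excess} of the Rydberg series.

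\subsection{Main results}
Let $Z>0$ be the nuclear charge and $\kappa\ge0$ the ratio of the electron mass to the nuclear mass. After removal of the center of mass, the Hamiltonian with $k$ electrons is
\[
 H_k=-\sum_{i=1}^k\Delta_i-\kappa\Big(\sum_{i=1}^k\nabla_i\Big)^2-\sum_{i=1}^k\frac{Z}{|x_i|}+\sum_{i<j}\frac1{|x_i-x_j|}
\]
on $\cH_k=\bigwedge^kL^2(\R^3;\C^2)$, with domain $H^2$. Set $\Sigma_k=\inf\sigma(H_k)$ and $\Sigma_0=0$. The following facts are classical.

\begin{theorem}[\cite{Zh60,ZS65,HS00}]\label{th:HVZ}
Let $k\ge1$.
\begin{enumerate}[i)]
\item The essential spectrum of $H_k$ is $[\Sigma_{k-1},+\infty)$.
\item If $Z>k-1$, then $\Sigma_k<\Sigma_{k-1}$.
\end{enumerate}
\end{theorem}

From now on $N\ge2$ and $Z>N-1$. We put
\[
 \theta=\frac{\kappa}{1+(N-1)\kappa},\qquad z=\frac{Z-N+1}{\sqrt{1+\theta}} .
\]
Then $z^2/4$ is the Rydberg constant for the reduced mass of one electron and the residual ion.

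The group $O(3)\times SU(2)$ acts on positions and spins. A \emph{sector} is specified by an orbital angular momentum $L$, a spin $S$ and a parity. In any representation of the group, $P$ denotes the orthogonal projection on the vectors with these quantum numbers and with $L_3=L$, $S_3=S$. We set
\[
 \cH=P\cH_N,\qquad \cK=P\big(\cH_{N-1}\otimes L^2(\mathbb S^2;\C^2)\big).
\]
The space $\cK$ describes the ion together with the direction and spin of the outer electron. The \emph{threshold} $\Sigma$ of the sector is the bottom of the spectrum of $H_{N-1}$ acting on $\cK$. We assume
\begin{equation}\label{eq:H}
 \Sigma<\Sigma_{N-2}.
\end{equation}
By Theorem \ref{th:HVZ}, this holds whenever $\Sigma=\Sigma_{N-1}$. Each of the other sectors contains only finitely many points of the discrete spectrum of $H_N$, see Remark \ref{rem:other}.

Under \eqref{eq:H}, $\Sigma$ is a discrete eigenvalue of $H_{N-1}$. Its eigenspace in $\cK$ is the \emph{channel space} $\cC$. By the triangle rule for angular momenta, $d:=\dim\cC$ is finite. Our main result is the following.

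\begin{theorem}\label{th:main}
Assume \eqref{eq:H}. The spectrum of $H_N|_{\cH}$ below $\Sigma$ is discrete, and there are real numbers $\mu_{j,k}$, $1\le j\le d$, $k\ge0$, with the following properties.
\begin{enumerate}[i)]
\item Apart from finitely many, the eigenvalues below $\Sigma$, repeated according to multiplicity, can be labeled as
\[
 E_{n,j}=\Sigma-\frac{z^2}{4\nu_{n,j}^2},\qquad n\ge n_0,\quad 1\le j\le d,
\]
in such a way that, for every $m\ge0$,
\begin{equation}\label{eq:main}
 n-\nu_{n,j}=\sum_{k=0}^m\frac{\mu_{j,k}}{\nu_{n,j}^{2k}}+O(n^{-2m-2}).
\end{equation}
\item The numbers $e^{2\pi i\mu_{j,0}}$ are the eigenvalues of the threshold scattering matrix $\sS_0$, a unitary operator on $\cC$.
\end{enumerate}
\end{theorem}

The matrix $\sS_0$ maps the incoming amplitude of a solution of $H_Nu=\Sigma u$ to its outgoing amplitude, see Proposition \ref{prop:S}. So point ii) is a many-body form of Seaton's relation between quantum defects and phase shifts \cite{Se83}. We make no assumption on the degeneracy of the ionic level or on its multipole moments, and $\Sigma$ is allowed to be an eigenvalue of $H_N$.

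For $N=2$ the ground state of the ion is spherically symmetric. Hence $d=1$ in each sector of parity $(-1)^L$, and we obtain:

\begin{corollary}
Let $N=2$, $Z>1$, $L\ge0$ and $S\in\{0,1\}$. Write the $n$-th eigenvalue in the sector of parity $(-1)^L$ as
\[
 -\frac{Z^2}{4(1+\kappa)}-\frac{z^2}{4\nu_n^2}.
\]
It is simple for large $n$, and $n-\nu_n\sim\sum_{k\ge0}\mu_k\nu_n^{-2k}$ for some real numbers $\mu_k$.
\end{corollary}

\subsection{Notations}
Scalar products are antilinear in the first variable, and a prime on a function denotes $\partial_r$. We set $T=H_N-\Sigma$. The binding energy $\eps>0$ and the effective quantum number $\nu>0$ are always related by
\[
 \eps=z^2/(4\nu^2).
\]

\subsubsection{Transverse operator}
Write $x=(x',x_N)$ and introduce the Jacobi coordinate
\[
 X=(1+\theta)^{-1/2}\Big(x_N-\theta\sum_{j<N}x_j\Big)=r\omega,\qquad \omega\in\mathbb S^2 .
\]
In the variables $(x',X)$, the kinetic part of $H_N$ is that of $H_{N-1}$ plus $-\Delta_X$. Consider functions in the range of $P$ that are antisymmetric in the first $N-1$ electrons. Multiplication by $(1+\theta)^{3/4}r$ identifies them isometrically with $\cK$-valued functions of $r$. With this identification
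\begin{equation}\label{eq:T}
 T=-\partial_r^2-\frac zr+h+\frac{\Lambda}{r^2}+I_r,\qquad
 I_r=\frac zr-\frac Z{|x_N|}+\sum_{j<N}\frac1{|x_N-x_j|},
\end{equation}
where $h=H_{N-1}-\Sigma$ and $\Lambda=-\Delta_{\mathbb S^2}$. Let $\Pi$ be the orthogonal projection of $\cK$ on $\cC=\ker h$, and $\Pi^\perp=1-\Pi$. Then $h\ge c_0\Pi^\perp$ for some $c_0>0$.

Let $\cK_\infty$ be the Fr\'echet space of all $\phi\in\cK$ such that $\langle x'\rangle^m(1+\Lambda)^m\phi$ belongs to $L^2(\mathbb S^2;H^2_{x'})$ for every $m$. We have
\begin{equation}\label{eq:CT}
 \cC\subset\cK_\infty,\qquad h^{-1}\Pi^\perp\cK_\infty\subset\cK_\infty .
\end{equation}
This is the Combes--Thomas argument \cite{CT73}. For small $\eta$, conjugation by $\langle\eta x'\rangle^m$ is a small relatively bounded perturbation of $H_{N-1}$. So its resolvent on a small circle around $\Sigma$ maps $\langle x'\rangle^{-m}L^2$ to $\langle x'\rangle^{-m}H^2$. The eigenprojection and the reduced resolvent are contour integrals over that circle.

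\subsubsection{Domain partition}
Let $\Omega=\{|x'|\le r/4,\ r\ge1\}$. In $\Omega$ we have $|x_j|\le|x_N|/3$ for $j<N$, and $\jx$ is comparable to $r$. Moreover $rI_r$ is a smooth function of $(x'/r,\omega)$ that vanishes at $x'=0$. Taylor's formula gives the multipole expansion
\begin{equation}\label{eq:multi}
 \Big|I_r-\sum_{2\le k<m}r^{-k}M_k\Big|\le C_m|x'|^{m-1}r^{-m}\quad\text{in }\Omega,\qquad m\ge2 .
\end{equation}
The $M_k$ are real polynomials in $x'$, smooth in $\omega$, and invariant under $O(3)$ and under permutations of $x_1,\dots,x_{N-1}$. They preserve $\cK_\infty$.

Let $\chi=\chi_1(|x'|/r)\chi_2(r/R)$ be a smooth cut-off with values in $[0,1]$. We take it supported in $\Omega\cap\{r\ge R\}$ and equal to $1$ where $|x'|\le r/8$ and $r\ge2R$. The radius $R\ge1$ is fixed in Proposition \ref{prop:BO}. Let $\chi^{(i)}$ be obtained from $\chi$ by exchanging the electrons $i$ and $N$. These $N$ functions have disjoint supports, so
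\[
 J_i=\sin\big(\tfrac\pi2\chi^{(i)}\big),\qquad J_0=\cos\Big(\tfrac\pi2\sum_{i}\chi^{(i)}\Big)
\]
satisfy $\sum_{i=0}^NJ_i^2=1$. Also $|\nabla J_i|\le C\jx^{-1}$, uniformly in $R$. We write $J=J_N$.

The antisymmetrizer $\cA=N^{-1/2}\big(1-\sum_{j<N}(jN)\big)$ commutes with $T$. It is isometric on $\cK$-valued functions supported in $\Omega$. We put $\cJ v=\cA(Jv)$, and we denote by $\cE$ the restriction of $\cJ$ to $\cC$-valued functions. Then
\[
 \cJ^*u=\sqrt N\,Ju,\qquad \cE^*=\Pi\cJ^*,\qquad \cE^*\cE=\Pi J^2\Pi=1+O(r^{-\infty}).
\]

\subsubsection{Weighted spaces}
$L^2_s$ and $H^k_s$ denote the functions of the sector that belong to $\jx^{-s}L^2$ and $\jx^{-s}H^k$, respectively. The norm of $L^2_s$ is $\|\cdot\|_s$. We use the same notation, with weight $r$, for $\cC$-valued functions on $(1,\infty)$. A function is \emph{tempered} if it belongs to some $L^2_s$. We set $\cS=\bigcap_sL^2_s$ and $\cS^2=\bigcap_sH^2_s$.

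By Hardy's inequality, the Coulomb potentials map $L^2$ to $H^{-1}$ and $H^1$ to $L^2$. Hence $u,Tu\in L^2_s$ implies $u\in H^2_s$, with
\begin{equation}\label{eq:ell}
 \|u\|_{H^2_s}\le C(\|u\|_s+\|Tu\|_s).
\end{equation}
Finally, a \emph{Borel sum} of a formal power series with coefficients in a Fr\'echet space is any smooth function having it as Taylor series.

\subsection{Structure of the paper}
Section \ref{sec:model} is about an auxiliary Coulomb equation on the half-line. In Section \ref{sec:count} we prove the Born--Oppenheimer lower bound and deduce an upper bound on the number of bound states. In Section \ref{sec:thr} we solve the Schr\"odinger equation to all orders in $\eps$ and obtain a unitary scattering matrix. Theorem \ref{th:main} is proved in Section \ref{sec:proof}, and Section \ref{sec:conc} lists what remains open. An algebraic lemma is placed in Appendix \ref{app}.

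\section{A Coulomb equation on the half-line}\label{sec:model}
Our comparison equation is
\begin{equation}\label{eq:model}
 y''=qy,\qquad q=\eps-\frac zr-\frac3{16r^2}.
\end{equation}
The last term is chosen so that the Levi-Civita substitution turns \eqref{eq:model} into a harmonic oscillator.

\begin{lemma}\label{lem:model}
Equation \eqref{eq:model} has solutions $y_+$ and $y_-=\overline{y_+}$, smooth in $(\eps,r)\in[0,\eps_0]\times(0,\infty)$ for some $\eps_0>0$, with the following properties.
\begin{enumerate}[i)]
\item For all $\eps$ we have $\overline{y_+}y_+'-\overline{y_+'}y_+=2i\sqrt z$. At $\eps=0$, $y_\pm$ is equal to
\[
 y^0_\pm(r)=r^{1/4}e^{\pm i(2\sqrt{zr}+\pi/4)}.
\]
\item If $r\ge1$ and $\eps r\le z/2$, then $|\partial_\eps^ky_\pm|+|\partial_\eps^ky'_\pm|\le C_kr^{2k+1}$ for every $k$.
\item For $\eps>0$, the solution $Y_\nu=e^{i\pi\nu}y_-+e^{-i\pi\nu}y_+$ and its derivatives decay exponentially as $r\to\infty$. As $\nu\to\infty$, with norms in $L^2(1,\infty)$,
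\[
 \|Y_\nu\|\to\infty,\qquad \|Y_\nu'\|+\|r^{-1/2}Y_\nu\|=o(\|Y_\nu\|).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
With $\xi=2\sqrt{zr}$ and $y=r^{1/4}w(\xi)$, equation \eqref{eq:model} becomes
\begin{equation}\label{eq:osc}
 \partial_\xi^2w=\Big(\frac{\eps\xi^2}{4z^2}-1\Big)w .
\end{equation}
For $\eps>0$ its decaying solution is the parabolic cylinder function $U(-2\nu,\xi/\sqrt{2\nu})$. By \cite[12.2.6--7]{DLMF} and the reflection formula for $\Gamma$, its Cauchy data at $\xi=0$ are proportional to
\begin{equation}\label{eq:data}
 \big(\cos(\pi\nu-\tfrac\pi4),\ \gamma\sin(\pi\nu-\tfrac\pi4)\big),\qquad
 \gamma=\frac{\Gamma(\nu+3/4)}{\sqrt\nu\,\Gamma(\nu+1/4)} .
\end{equation}
Stirling's series \cite[5.11.8]{DLMF} gives
\[
 \log\gamma\sim\sum_{k\ge2}\frac{(-1)^k\big(B_k(\frac34)-B_k(\frac14)\big)}{k(k-1)\nu^{k-1}} .
\]
The Bernoulli polynomials satisfy $B_k(\frac34)=(-1)^kB_k(\frac14)$, so only even powers of $1/\nu$ remain. The expansion holds in a complex sector. By Cauchy's estimates, $\gamma$ is therefore a smooth function of $\eps\in[0,\eps_0]$, equal to $1$ at $\eps=0$.

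Define $y_\pm$ through the solutions $w_\pm$ of \eqref{eq:osc} with Cauchy data
\[
 e^{\pm i\pi/4}\big(\gamma^{-1/2},\pm i\gamma^{1/2}\big).
\]
Point i) follows. The data of $e^{i\pi\nu}w_-+e^{-i\pi\nu}w_+$ are $2\gamma^{-1/2}$ times \eqref{eq:data}, so $Y_\nu$ decays.

For any solution of \eqref{eq:osc}, the energy $|\partial_\xi w|^2+(1-\eps r/z)|w|^2$ is non-increasing in $\xi$. So the forward propagator is uniformly bounded in the region $\eps r\le z/2$. Duhamel's formula and induction on $k$ show that $\partial_\eps^kw_\pm$ and $\partial_\xi\partial_\eps^kw_\pm$ are $O(\langle\xi\rangle^{3k})$ there. This gives ii).

On compact sets, $Y_\nu=2r^{1/4}\cos(2\sqrt{zr}+\frac\pi4-\pi\nu)+o(1)$ in the $C^1$ sense. Hence $\|Y_\nu\|\to\infty$. For each $\rho>1$ we have $\|r^{-1/2}Y_\nu\|^2\le C_\rho+\rho^{-1}\|Y_\nu\|^2$. Finally, $Y_\nu$ is real and
\[
 \|Y_\nu'\|^2=-Y_\nu(1)Y_\nu'(1)-\int_1^\infty qY_\nu^2\,\rd r\le C+C\|r^{-1/2}Y_\nu\|^2 .\qedhere
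\]
\end{proof}

\section{Atom: Upper bound on the number of bound states}\label{sec:count}
The next estimate is the counterpart of the Born--Oppenheimer lower bound of \cite[\S3.2]{DLO18}. The localization in its first two steps is the usual one for $N$-body systems \cite{HS00}.

\begin{proposition}\label{prop:BO}
There are $C_1,c>0$, a radius $R>C_1/z$ and a bounded finite rank operator $\sK$ such that the following holds. The vector $\sK u$ depends only on the restriction of $u$ to a fixed ball. For all $u\in H^1_0:=\cH\cap H^1$, with $f=\cE^*u$,
\begin{equation}\label{eq:BO}
 \langle u,Tu\rangle\ge\int_R^\infty\Big(|f'|^2-\Big(\frac zr+\frac{C_1}{r^2}\Big)|f|^2\Big)\rd r
 +c\big(\|u\|^2-\|f\|^2\big)-|\sK u|^2 .
\end{equation}
\end{proposition}

\begin{proof}[Proof step 1: Localization]
Put $v=\cJ^*u$, $v^\perp=\Pi^\perp v$ and $\phi=J_0u$. By antisymmetry, the $N$ outer regions contribute equally to the IMS formula. Hence
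\begin{gather*}
 \langle u,Tu\rangle\ge\langle v,(T-Cr^{-2})v\rangle+\langle\phi,(T-C\jx^{-2})\phi\rangle,\\
 \|u\|^2=\|f\|^2+\|v^\perp\|^2+\|\phi\|^2,
\end{gather*}
where $C$ does not depend on $R$.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Proof step 2: The region where no electron escapes alone]
Outside a ball, every point of the support of $J_0$ has two electrons $i,j$ with $|x_i|,|x_j|\ge c|x|$. Use a second quadratic partition of unity on this support, with gradients $O(\jx^{-1})$. It consists of one compactly supported function and of one function for each pair $i,j$. The latter is symmetric in the other electrons, and $|x_i|,|x_j|\ge c|x|/2$ on its support.

On such a piece we drop the repulsion terms involving $i$ or $j$. We also drop the kinetic energy of these two electrons relative to the rest of the atom. This gives $H_N\ge\Sigma_{N-2}-C\jx^{-1}$ on that piece. Altogether,
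\[
 \langle\phi,(T-C\jx^{-2})\phi\rangle\ge(\Sigma_{N-2}-\Sigma)\|\phi\|^2-C\|\phi\|_{-1/2}^2 .
\]
The left-hand side is also at least $\frac12\|\nabla\phi\|^2-C\|\phi\|^2$. By \eqref{eq:H}, a convex combination of the two bounds is at least $2c\|\phi\|_{H^1}^2-C\|\phi\|^2_{-1/2}$.

The embedding of $H^1$ in $\jx^{1/2}L^2$ is compact. So there are finitely many $g_k\in C_c^\infty$ with
\[
 C\|\phi\|_{-1/2}^2\le c\|\phi\|_{H^1}^2+\sum_k|\langle g_k,\phi\rangle|^2 .
\]
With $\sK u=(\langle g_k,J_0u\rangle)_k$, the contribution of $\phi$ is at least $c\|\phi\|^2-|\sK u|^2$. This step is valid for any fixed $R$.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Proof step 3: Projection on the channel space]
Since $v$ is supported in $\Omega$, we may replace $I_r$ by $1_\Omega I_r$. By \eqref{eq:multi} with $m=2$ and by \eqref{eq:CT}, we have the operator norm bounds $\|1_\Omega I_r\|\le C/r$ and $\|1_\Omega I_r\Pi\|\le C/r^2$. Therefore
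\[
 \langle v(r),I_rv(r)\rangle\ge-Cr^{-2}|f(r)|^2-Cr^{-1}|v^\perp(r)|^2 .
\]
We insert this in \eqref{eq:T} and use $\Lambda\ge0$, $h\ge c_0\Pi^\perp$ and $|v'|\ge|f'|$. We obtain
\[
 \langle v,(T-Cr^{-2})v\rangle\ge\int_R^\infty\Big(|f'|^2-\Big(\frac zr+\frac{C_1}{r^2}\Big)|f|^2+\Big(c_0-\frac{C_2}r\Big)|v^\perp|^2\Big)\rd r,
\]
with $C_1,C_2$ independent of $R$. It remains to fix $R>\max\{1,\,C_1/z,\,2C_2/c_0\}$.
\end{proof}

\begin{corollary}\label{cor:count}
The spectrum of $T$ in $\cH$ is discrete below $0$. For every $\nu>0$, the number of its eigenvalues in $(-\infty,-z^2/(4\nu^2)]$ is at most $d\nu+\operatorname{rank}\sK$.
\end{corollary}

\begin{proof}
Put $\rho=C_1/z<R$. For $r>\rho$ we have $z/r+C_1/r^2\le z/(r-\rho)$. The Dirichlet operator $-\partial_r^2-z/(r-\rho)$ on $(\rho,\infty)$ is the radial hydrogen operator, with eigenvalues $-z^2/(4n^2)$, $n\ge1$.

Suppose that $\sK u=0$, and that each of the $d$ components of $f$ is orthogonal to the first $\lfloor\nu\rfloor$ eigenfunctions of this operator. Since $\|f\|\le\|u\|$, inequality \eqref{eq:BO} gives
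\[
 \langle u,Tu\rangle\ge-\frac{z^2}{4(\lfloor\nu\rfloor+1)^2}\|u\|^2 .
\]
The claim follows from the min-max principle.
\end{proof}

\begin{remark}\label{rem:other}
Suppose that the threshold of a sector is larger than $\Sigma_{N-1}$. The same proof, with $\Sigma_{N-1}$ in place of $\Sigma$ and $\cC=\{0\}$, shows that the sector has finitely many eigenvalues below $\Sigma_{N-1}$.
\end{remark}

\section{Atom: Solutions near the threshold}\label{sec:thr}

\subsection{Outer solutions}
Let $y$ be a $\cC$-valued solution of \eqref{eq:model}. As in Olver's method for ordinary differential equations \cite{Ol74}, we look for a solution of $(T+\eps)v=0$ of the form $v=Ay+By'$. Here $A$ and $B$ map $\cC$ to $\cK_\infty$. We have $v'=\hat Ay+\hat By'$, where
\[
 \hat A=A'+qB,\qquad \hat B=A+B' .
\]
By \eqref{eq:T} and \eqref{eq:multi}, $T+\eps$ is formally equal to $-\partial_r^2+q+h+W$, with
\[
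 W=\big(\Lambda+\tfrac3{16}\big)r^{-2}+\sum_{k\ge2}M_kr^{-k}.
\]
Collecting the coefficients of $y$ and $y'$ gives the system
\begin{subequations}\label{eq:AB}
\begin{align}
 (h+W)A&=A''+2qB'+q'B,\label{eq:A}\\
 (h+W)B&=2A'+B''.\label{eq:B}
\end{align}
\end{subequations}
The Wronskian $\langle v,\tilde v'\rangle-\langle v',\tilde v\rangle$ of two such functions is a sesquilinear form in $(y,y')$ and $(\tilde y,\tilde y')$. Its blocks are
\begin{align*}
 \Theta_{11}&=A^*\hat A-\hat A^*A, & \Theta_{12}&=A^*\hat B-\hat A^*B,\\
 \Theta_{21}&=-\Theta_{12}^*, & \Theta_{22}&=B^*\hat B-\hat B^*B .
\end{align*}

\begin{lemma}\label{lem:formal}
System \eqref{eq:AB} has a solution in formal power series in $\eps$ and $1/r$, with coefficients in $\mathcal L(\cC,\cK_\infty)$, such that the constant term of $A$ is the inclusion $\iota$ of $\cC$, and
\begin{equation}\label{eq:Theta}
 \Theta_{11}=\Theta_{22}=0,\qquad\Theta_{12}=-\Theta_{21}=1 .
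\end{equation}
\end{lemma}

\begin{proof}
Give degree $1$ to both $\eps$ and $1/r$. Let $\mathcal P_m$ be the space of homogeneous polynomials of degree $m$, and let $A_m,B_m$ be the homogeneous parts of $A,B$. The operator $\partial_r$ maps $\mathcal P_m$ onto $r^{-2}\mathcal P_{m-1}$, where $\mathcal P_{-1}=\{0\}$.

The lowest order part of $2q\partial_r+q'$ is $D=2(\eps-z/r)\partial_r+z/r^2$. It satisfies
\[
 D(\eps^{m-k}r^{-k})=r^{-2}\big((2k+1)z\,\eps^{m-k}r^{-k}-2k\,\eps^{m-k+1}r^{-(k-1)}\big).
\]
This is triangular with non-zero diagonal. Hence
\begin{equation}\label{eq:D}
 D:\mathcal P_m\to r^{-2}\mathcal P_m\quad\text{is bijective.}
\end{equation}

Start from $A_0=\iota$, and suppose that the terms of degree less than $m$ are known. We determine $A_m$ and $B_m$ in three steps.
\begin{enumerate}[(a)]
\item The $\Pi^\perp$-parts of \eqref{eq:AB} in degree $m$ give $hA_m$ and $hB_m$ in terms of lower degrees. By \eqref{eq:CT}, they determine $\Pi^\perp A_m$ and $\Pi^\perp B_m$.
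\item The $\Pi$-part of \eqref{eq:B} in degree $m+1$ gives $2\partial_r\Pi A_m$ in terms of $B_0,\dots,B_{m-1}$. This expression is divisible by $r^{-2}$, so it has a primitive in $\mathcal P_m$. For $m=0$ it vanishes.
\item The $\Pi$-part of \eqref{eq:A} in degree $m+2$ gives $D\Pi B_m$ in terms of $A_0,\dots,A_m$ and $B_{m-1}$. This expression is also divisible by $r^{-2}$, so \eqref{eq:D} determines $\Pi B_m$.
\end{enumerate}
The $\Pi$-part of \eqref{eq:A} has no terms of degree $0$ or $1$, and that of \eqref{eq:B} has none of degree $0$. So \eqref{eq:AB} is solved.

We now normalize. Since $h+W$ is symmetric, the Wronskian is formally constant. With $\sigma=\Theta_{12}+\Theta_{21}$, this means
\[
 \Theta_{11}'=-q\sigma,\qquad \Theta_{12}'=\Theta_{21}'=-\Theta_{11}-q\Theta_{22},\qquad\Theta_{22}'=-\sigma .
\]
It follows that $\Theta_{11}=\frac12\Theta_{22}''-q\Theta_{22}$, and then that $\frac12\Theta_{22}'''=2q\Theta_{22}'+q'\Theta_{22}$. So $D$ annihilates the lowest homogeneous part of $\Theta_{22}$, and \eqref{eq:D} forces $\Theta_{22}=0$.

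Then $\Theta_{11}=\sigma=0$, and $\Theta_{12}=G(\eps)$ is a Hermitian series that does not depend on $r$. Its constant term is $\iota^*\iota=1$. Replacing $A,B$ by $AG^{-1/2},BG^{-1/2}$ preserves \eqref{eq:AB} and yields \eqref{eq:Theta}.
\end{proof}

From now on $A$ and $B$ denote Borel sums of these series, smooth in $(\eps,1/r)\in[0,\eps_0]\times[0,1]$. For a $\cC$-valued solution $y$ of \eqref{eq:model} we define
\[
 \cU_\eps y=\cJ(Ay+By').
\]
For $a\in\cC$, let $u^\pm a=\sum_k\eps^ku^\pm_ka$ be the Taylor series of $\cU_\eps(y_\pm a)$ at $\eps=0$. Its coefficients are tempered, by Lemma \ref{lem:model} ii). We put
\[
 F^\pm=(T+\eps)u^\pm=\sum_k\eps^kF^\pm_k .
\]
Since $A-\iota=O(1/r)$ at $\eps=0$ and $(y_\pm^0)'=O(r^{-1/4})$, we have
\begin{equation}\label{eq:lead}
 u^\pm_0a-\cE(y^0_\pm a)\in L^2_{-1/2}.
\end{equation}

\begin{lemma}\label{lem:outer}
\begin{enumerate}[i)]
\item We have $(T+\eps)\cU_\eps y=\cA(R_1y+R_2y')$. The maps $R_i(\eps,r):\cC\to\cK$ produce functions supported in $\Omega$, and for all $k,m$,
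\[
 \|\partial_\eps^kR_i(\eps,r)\|\le C_{k,m}(\eps+1/r)^m .
\]
In particular, $F_k^\pm a\in\cS$.
\item Let $u=u^-a+u^+b+g$ and $\tilde u=u^-\tilde a+u^+\tilde b+\tilde g$, with $a,b,\tilde a,\tilde b\in\cC[[\eps]]$ and $g,\tilde g\in\cS^2[[\eps]]$. Then, as formal series in the real variable $\eps$,
\begin{equation}\label{eq:Green}
 \langle(T+\eps)u,\tilde u\rangle-\langle u,(T+\eps)\tilde u\rangle=2i\sqrt z\,\big(\langle b,\tilde b\rangle-\langle a,\tilde a\rangle\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
i) The derivatives of $J$ are supported where $r\le2R$ or $|x'|\ge r/8$. Since $A$ and $B$ take values in $\cK_\infty$, the commutator $[T,J]$ contributes terms of order $O(r^{-\infty})$.

In the other terms, replace $I_r$ by the sum in \eqref{eq:multi}, at a cost $O(r^{-m})$. What is left is $J$ times a smooth function of $(\eps,1/r)$. By \eqref{eq:AB}, this function vanishes to order $m$ at the origin. These estimates can be differentiated in $\eps$, and $m$ is arbitrary. The last assertion follows from Lemma \ref{lem:model} ii).

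ii) The terms containing $g$ or $\tilde g$ cancel by integration by parts. So let $u=\cJ v$ and $\tilde u=\cJ\tilde v$. The transverse part of \eqref{eq:T} is symmetric. Hence each coefficient of the left-hand side of \eqref{eq:Green} is the limit, as $r\to\infty$, of the corresponding coefficient of
\[
 \langle Jv,(J\tilde v)'\rangle_\cK-\langle(Jv)',J\tilde v\rangle_\cK .
\]
By \eqref{eq:Theta} and Lemma \ref{lem:model} ii), this is $\langle y,\tilde y'\rangle-\langle y',\tilde y\rangle+O(r^{-\infty})$, coefficient by coefficient. Here $y=y_-a+y_+b$ and $\tilde y=y_-\tilde a+y_+\tilde b$. We conclude with Lemma \ref{lem:model} i).
\end{proof}

\subsection{The equation at the threshold}
The two lemmas of this subsection are close to results of \cite{FS04,SW24}. We give direct proofs based on Proposition \ref{prop:BO}.

\begin{lemma}\label{lem:gain}
Let $s\in\frac12\mathbb Z$, $u\in L^2_s$ and $Tu\in L^2_{s+2}$.
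\begin{enumerate}[i)]
\item If $s\ne-1$, then $u\in L^2_{s+1/2}$ and $\|u\|_{s+1/2}\le C(\|u\|_s+\|Tu\|_{s+2})$.
\item If $s=-1$, then $u-\cE(y^0_-a+y^0_+b)\in L^2_{-1/2}$ for some $a,b\in\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathfrak m=\|u\|_s+\|Tu\|_{s+2}$. By \eqref{eq:ell}, $\|u\|_{H^2_s}\le C\mathfrak m$. Let $t=-\partial_r^2-z/r-3/(16r^2)$. For a $\cC$-valued function $\varphi$, formula \eqref{eq:T} gives
\[
 (T\cE-\cE t)\varphi=\cA\Big(J\big((\Lambda+\tfrac3{16})r^{-2}+I_r\big)\varphi+[T,J]\varphi\Big).
\]
The first term is $O(r^{-2})|\varphi|$. The commutator is a first order operator in $r$ whose coefficients, with their derivatives, are $O(r^{-\infty})$. So $T\cE-\cE t$ maps $H^1_s$ to $L^2_{s+2}$, and so does its formal adjoint $\cE^*T-t\cE^*$.

Set $f=\cE^*u$ and $w=u-\cE f$. Then
\[
 Tw=Tu-\cE tf-(T\cE-\cE t)f,\qquad \cE^*w=(1-\cE^*\cE)f .
\]
Therefore
\begin{equation}\label{eq:three}
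 \|w\|_s+\|tf\|_{s+2}+\|Tw\|_{s+2}+\|\cE^*w\|_{s+2}\le C\mathfrak m .
\end{equation}

\emph{Estimate of $w$.} For $0<\eta<1$, let $\rho=\jx^{s+1}\langle\eta x\rangle^{-1}$. Then $\rho w\in H^2$, and $|\nabla\rho|\le C\jx^s$ uniformly in $\eta$. We apply \eqref{eq:BO} to $\rho w$ and commute $\rho$ with $T$. This gives
\[
 c\|\rho w\|^2\le\operatorname{Re}\langle\rho w,\rho Tw\rangle+C\|w\|_s^2+C\|\cE^*(\rho w)\|^2 .
\]
In $\Omega$, the weight $\rho$ differs by $O(r^s|x'|)$ from its value at $x'=0$ with the same $X$. That value depends only on $r$. Since $\Pi|x'|$ is bounded,
\[
 \|\cE^*(\rho w)\|\le C\big(\|\cE^*w\|_{s+1}+\|w\|_s\big).
\]
Using \eqref{eq:three} and letting $\eta\to0$, we obtain $\|w\|_{s+1}\le C\mathfrak m$.

\emph{Estimate of $f$.} The function $f$ vanishes for $r\le R$, and $ty_\pm^0=0$. By variation of constants,
\[
 f(r)=\int_1^rk(r,r_1)\,(tf)(r_1)\,\rd r_1,
\]
where $k$ is a linear combination of $y^0_+(r)y^0_-(r_1)$ and $y^0_-(r)y^0_+(r_1)$. In particular, $|k|\le C(rr_1)^{1/4}$. We use Hardy's inequalities
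\[
 \Big\|r^\alpha\!\int_1^r\!\psi\Big\|\le C\|r^{\alpha+1}\psi\|\quad(\alpha<-\tfrac12),\qquad
 \Big\|r^\alpha\!\int_r^\infty\!\psi\Big\|\le C\|r^{\alpha+1}\psi\|\quad(\alpha>-\tfrac12),
\]
with $\alpha=s+\frac34$ and $\psi=r^{1/4}|tf|$.

If $s\le-\frac32$, the first inequality gives $\|f\|_{s+1/2}\le C\mathfrak m$. If $s\ge-1$, we write $\int_1^r=\int_1^\infty-\int_r^\infty$. The second inequality then gives
\[
 \|f-y^0_-a-y^0_+b\|_{s+1/2}\le C\mathfrak m
\]
for some $a,b\in\cC$. A non-zero function $y_-^0a+y_+^0b$ does not belong to $L^2_{-1/2}$. So $a=b=0$ when $s\ge-\frac12$. Since $u=w+\cE f$, the lemma follows.
\end{proof}

Let $\cZ$ be the kernel of $T$ in $\cH$.

\begin{lemma}\label{lem:solve}
\begin{enumerate}[i)]
\item If $u$ is tempered and $Tu\in\cS$, then $u=u_0^-a+u_0^+b+g$ with $a,b\in\cC$ and $g\in\cS^2$. If moreover $u\in L^2_{-1/2}$, then $u\in\cS^2$.
\item The space $\cZ$ is finite dimensional and contained in $\cS^2$.
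\item Every $F\in\cS$ orthogonal to $\cZ$ can be written as $F=F_0^+b+Tg$, with $b\in\cC$ and $g\in\cS^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) If $u\in L^2_{-1/2}$, we iterate Lemma \ref{lem:gain} i) and use \eqref{eq:ell} to get $u\in\cS^2$. In general, iteration gives $u\in L^2_{-1}$. By Lemma \ref{lem:gain} ii) and \eqref{eq:lead}, the function $g=u-u_0^-a-u_0^+b$ belongs to $L^2_{-1/2}$ for suitable $a,b$. Since $Tg\in\cS$, the first case applies to $g$.

ii) Equip $\mathcal D=\{u\in\cH:Tu\in L^2_2\}$ with the norm $\|u\|+\|Tu\|_2$. By Lemma \ref{lem:gain} with $s=0$ and by \eqref{eq:ell}, $\mathcal D$ embeds in $H^2\cap L^2_{1/2}$. It therefore embeds compactly in $\cH$. By Peetre's lemma, $T:\mathcal D\to L^2_2$ has a finite dimensional kernel and a closed range. The inclusion $\cZ\subset\cS^2$ follows from i).

iii) The subspace $T\mathcal D+F_0^+\cC$ of $L^2_2$ is closed. Let $w\in L^2_{-2}$ annihilate it. Then $Tw=0$, so $w=u_0^-a+u_0^+b+g$ by i).

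The constant term of \eqref{eq:Green} for the pair $(w,w)$ gives $|a|=|b|$. For the pair $(w,u_0^+b)$ it gives
\[
 2i\sqrt z\,|b|^2=-\langle w,F_0^+b\rangle=0 .
\]
Hence $a=b=0$ and $w\in\cZ$. By duality, $F=F_0^+b+Tg$ for some $b\in\cC$ and $g\in\mathcal D$. Finally, $g\in\cS^2$ by i).
\end{proof}

\subsection{The scattering matrix}

\begin{proposition}\label{prop:S}
There are formal series $\sS=\sum_k\eps^k\sS_k$ and $\mathsf g=\sum_k\eps^k\mathsf g_k$, with linear maps $\sS_k:\cC\to\cC$ and $\mathsf g_k:\cC\to\cS^2$, such that
\begin{equation}\label{eq:S}
 (T+\eps)(u^-+u^+\sS+\mathsf g)=0,\qquad \sS^*\sS=1 .
\end{equation}
For $a\in\cC$, the vector $b=\sS_0a$ is the only one for which $Tu=0$ has a solution in $\cE(y_-^0a+y^0_+b)+L^2_{-1/2}$.
\end{proposition}

\begin{proof}
Let $a$ run over a basis of $\cC$, and put $\mathsf g_{-1}=0$. The coefficient of $\eps^k$ in the first equation reads
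\[
 F_0^+\sS_ka+T\mathsf g_ka=-\mathsf g_{k-1}a-F_k^-a-\sum_{i<k}F^+_{k-i}\sS_ia .
\]
The right-hand side belongs to $\cS$. For $k=0$ it equals $-Tu_0^-a$, which is orthogonal to $\cZ$ because $\cZ\subset\cS^2$. For $k\ge1$, we make it orthogonal to $\cZ$ by adding an element of $\cZ$ to $\mathsf g_{k-1}a$. This does not affect the earlier equations. Lemma \ref{lem:solve} iii) then provides $\sS_ka$ and $\mathsf g_ka$.

Formula \eqref{eq:Green}, applied to two of the resulting solutions, gives $\sS^*\sS=1$.

By \eqref{eq:lead}, $b=\sS_0a$ has the stated property. Suppose that $\tilde b$ has it too. By Lemma \ref{lem:solve} i), the difference of the two solutions belongs to $u_0^+(b-\tilde b)+\cS^2$. The constant term of \eqref{eq:Green} then gives $b=\tilde b$.
\end{proof}

\section{Atom: Rydberg series}\label{sec:proof}
This section contains the proof of Theorem \ref{th:main}.

\begin{proof}[Proof step 1: Quantization condition]
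By Lemma \ref{lem:diag}, there are real formal series $\mu_j(\eps)$ with $\mu_j(0)\in[0,1)$, and orthonormal formal vectors $a_j(\eps)$, such that
\[
 \sS a_j=e^{2\pi i\mu_j}a_j,\qquad 1\le j\le d .
\]
Put $g_j=\mathsf ga_j$. We replace $\mu_j$, $a_j$ and $g_j$ by Borel sums with values in $\R$, $\cC$ and $\cH\cap H^2$, respectively. For equal series $\mu_j$ we choose the same sum.

For large $n$, the equation
\begin{equation}\label{eq:quant}
 \nu+\mu_j\big(z^2/(4\nu^2)\big)=n
\end{equation}
has a unique solution $\tilde\nu_{n,j}=n-\mu_j(0)+O(n^{-2})$. Let $\eps_{n,j}=z^2/(4\tilde\nu_{n,j}^2)$.

Two different formal series differ at some finite order. So there is an exponent $p$ with the following property. For large $n$ and $n'$, either $n=n'$ and $\mu_j=\mu_{j'}$, or
\begin{equation}\label{eq:sep}
 |\eps_{n,j}-\eps_{n',j'}|\ge\min\{n,n'\}^{-p}.
\end{equation}
\renewcommand{\qedsymbol}{}
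\end{proof}

\begin{proof}[Proof step 2: Quasimodes]
For $\eps\in[0,\eps_0]$ put
\[
 y_j=(y_-+e^{2\pi i\mu_j}y_+)a_j,\qquad u_j=\cU_\eps y_j+g_j .
\]
Now take $\nu=\tilde\nu_{n,j}$ and $\eps=\eps_{n,j}$. By \eqref{eq:quant}, $e^{2\pi i\mu_j}=e^{-2\pi i\nu}$, so $y_j=e^{-i\pi\nu}Y_\nu a_j$. This function decays exponentially, so $u_j$ belongs to $\cH\cap H^2$. We claim that, for every $k$,
\begin{equation}\label{eq:qm}
 \|(T+\eps)u_j\|\le C_k\eps^k\|Y_\nu\| .
\end{equation}

By Lemma \ref{lem:outer} i), $(T+\eps)\cU_\eps y_j=\cA\,\Phi(\eps,\cdot)$, where $\Phi=R_1y_j+R_2y_j'$. Let $\Phi_k$ be the Taylor polynomial of $\Phi$ in $\eps$ of degree $k-1$. Its coefficients are $O(r^{-\infty})$. We distinguish two regions.
\begin{enumerate}[(a)]
\item Let $r\le z/(2\eps)$. Lemmas \ref{lem:model} ii) and \ref{lem:outer} i) give $|\partial_\eps^k\Phi|\le C_kr^{-1}$ on the whole interval $[0,\eps]$. By Taylor's formula, $\Phi-\Phi_k$ is $O(\eps^k)$ in $L^2$ on this region.
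\item Let $r\ge z/(2\eps)$. There $|\Phi|\le C_k\eps^k(|Y_\nu|+|Y_\nu'|)$, and $\Phi_k$ is $O(\eps^k)$ in $L^2$.
\end{enumerate}
Moreover, \eqref{eq:S} shows that $\cA\Phi_k+(T+\eps)g_j=O(\eps^k)$ in $\cH$. With Lemma \ref{lem:model} iii), this proves \eqref{eq:qm}.

Next, $A-\iota=O(\eps+1/r)$, while $B$ and $g_j$ are bounded. So Lemma \ref{lem:model} iii) also gives
\[
 u_j=e^{-i\pi\nu}\cE\big(Y_\nu a_j(0)\big)+o(\|Y_\nu\|).
\]
Let $d_j$ be the number of indices $j'$ with $\mu_{j'}=\mu_j$. These indices share the same $\nu$ and $\eps$. Since $\cE^*\cE=1+O(r^{-\infty})$, the Gram matrix of the $d_j$ vectors $u_{j'}/\|Y_\nu\|$ tends to the identity as $n\to\infty$.

By \eqref{eq:qm} and the spectral theorem, we conclude the following. For each $m\ge3$ and all $n\ge n(m)$, the interval
\[
 \mathcal I^m_{n,j}=[-\eps_{n,j}-n^{-m},\,-\eps_{n,j}+n^{-m}]
\]
contains at least $d_j$ eigenvalues of $T$.
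\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Proof step 3: Finiteness of the excess]
Fix $m_0>\max\{p,3\}$. By \eqref{eq:sep}, the intervals $\mathcal I^{m_0}_{n,j}$ with $n\ge n_0$ are pairwise equal or disjoint, provided $n_0$ is large. In each of them, select $d_j$ eigenvalues. At least $d\nu-C$ of the selected eigenvalues lie below $-z^2/(4\nu^2)$.

By Corollary \ref{cor:count}, the number of unselected eigenvalues below $-z^2/(4\nu^2)$ is at most $C+\operatorname{rank}\sK$. This bound does not depend on $\nu$. So only finitely many negative eigenvalues are unselected. After increasing $n_0$, each $\mathcal I^{m_0}_{n,j}$ contains exactly $d_j$ eigenvalues, and only finitely many negative eigenvalues lie outside these intervals.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Proof step 4: Conclusion]
Label the eigenvalues in $\mathcal I_{n,j}^{m_0}$ as $E_{n,j'}-\Sigma$, where $j'$ runs over the $d_j$ indices with $\mu_{j'}=\mu_j$. By step 2, for each $m$ they all belong to $\mathcal I^m_{n,j}$ once $n$ is large. Thus
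\[
 E_{n,j}=\Sigma-\eps_{n,j}+O(n^{-\infty}),\qquad \nu_{n,j}=\tilde\nu_{n,j}+O(n^{-\infty}).
\]
Expanding \eqref{eq:quant} by Taylor's formula gives \eqref{eq:main}, with
\[
 \mu_{j,k}=\frac1{k!}\Big(\frac{z^2}4\Big)^k\partial_\eps^k\mu_j(0).
\]
Point ii) is the constant term of $\sS a_j=e^{2\pi i\mu_j}a_j$.
\end{proof}

\section{Conclusion}\label{sec:conc}
The two parts of the Rydberg--Ritz law have different origins in the proof.
\begin{enumerate}[i)]
\item The number of series is fixed by the Born--Oppenheimer bound. Exchange, polarization and recoil cost only a potential $O(r^{-2})$ and a perturbation of finite rank.
\item The absence of odd powers and of logarithms comes from \eqref{eq:D}. This lets us absorb all the long-range corrections into power series in $\eps$ and $1/r$.
\end{enumerate}
We do not claim that the series in \eqref{eq:main} converge, and our estimates are not uniform in $L$. Uniformity in the angular momentum would be needed for molecules with fixed nuclei, where infinitely many channels are coupled. We have also not shown that $\sS$ is the Taylor series of the physical scattering matrix above the threshold.

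\appendix
\section{Diagonalization of formal unitary series}\label{app}
The following is the formal version of Rellich's theorem, cf.\ \cite[Ch.~II, \S6]{Ka95}.

\begin{lemma}\label{lem:diag}
Let $\sS$ be a $d\times d$ matrix over $\C[[\eps]]$ with $\sS^*\sS=1$. Then $\C[[\eps]]^d$ has an orthonormal basis of eigenvectors of $\sS$. The eigenvalues have the form $e^{2\pi i\mu_j}$, with $\mu_j\in\R[[\eps]]$ and $\mu_j(0)\in[0,1)$.
\end{lemma}

\begin{proof}
Choose $\lambda$ of modulus $1$ outside the spectrum of $\sS(0)$. The series $Q=i(\lambda+\sS)(\lambda-\sS)^{-1}$ is Hermitian, and it suffices to diagonalize it. We argue by induction on $d$.

If $Q$ is scalar, there is nothing to prove. Otherwise $Q=k(\eps)+\eps^lQ_1$, where $k$ is a real polynomial and $Q_1(0)$ is not scalar. Take the Riesz integrals of $Q_1$ around the distinct eigenvalues of $Q_1(0)$. They are formal series $P_i$ of orthogonal projections, which commute with $Q$ and sum to $1$.

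Apply each $P_i$ to a basis of the range of $P_i(0)$, and orthonormalize. In the resulting basis $Q$ is block diagonal with smaller blocks, so the induction hypothesis applies. Finally, the eigenvalues of $\sS$ are formal series of modulus $1$, so they have the stated form.
\end{proof}

\end{document}
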